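# Almost global stability of periodic capillarity-gravity water waves of arbitrary amplitude

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider two-dimensional deep water with gravity and surface tension. We show that almost every Stokes wave, in any analytic family issued from the rest state, obeys the following alternative. Either its linearization has an exponentially growing mode, or every smooth perturbation of size $\delta$ generates a solution that exists, and stays within $O(\delta)$ of the translates of the wave, up to time $\delta^{-N}$ for any $N$. The amplitude is arbitrary, the surface may overhang, and the perturbation may have any multiple of the period of the wave. We assume neither a symmetry of the perturbation nor a sign for the second variation of the energy.

The proof combines an energy inequality for large solutions with a purely formal normal form. The frequencies of a large wave are not explicit. We prove that they are non resonant by continuing them analytically to the rest state, where resonant triads create poles that cannot cancel.

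# 0. Introduction

## 0.1 Main theorem

We study an incompressible irrotational fluid of infinite depth, subject to gravity $g$ and to surface tension, the latter normalized to one. Since the surface may overhang, we describe it by a conformal map, as in [DKSZ].

Fix an integer $q\ge1$ and set $\mathbb T=\mathbb R/2\pi q\mathbb Z$. We write $\langle f\rangle$ for the mean of $f$ on $\mathbb T$, and
$$\Pi f=f-\langle f\rangle,\qquad D=-i\partial_\alpha,\qquad \mathcal H=-i\operatorname{sign}D .$$
The unknown is a pair $u=(y,\psi)$ of real functions with zero mean. It is measured by the norms $\|\cdot\|_s$ of
$$X^s=H_0^{s+1}(\mathbb T)\times H_0^{s+1/2}(\mathbb T).$$
The surface is the curve
$$Z=x+i\big(y-\langle y|D|y\rangle\big),\qquad x=\alpha+\mathcal Hy ,$$
whose mean level is zero, and $\psi$ is the trace on it of the velocity potential. We call $u$ *admissible* if $Z$ is injective on $\mathbb R$ and $J=|Z_\alpha|$ does not vanish. Then $Z$ extends to a conformal map from the lower half plane onto the fluid domain. With $K=J^{-3}(x_\alpha y_{\alpha\alpha}-y_\alpha x_{\alpha\alpha})$ the curvature and $b=J^{-2}|D|\psi$, the water waves equations read
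$$
\begin{aligned}
y_t&=\Pi\big(x_\alpha b+y_\alpha\mathcal Hb\big),\\
\psi_t&=\Pi\Big(\psi_\alpha\mathcal Hb+\frac{(|D|\psi)^2-\psi_\alpha^2}{2J^2}-gy+K\Big).
\end{aligned}\tag{0.1}
$$
We use the local theory [AmM, CoS] in the following form. A smooth admissible datum generates a unique smooth solution. This solution can be continued as long as it stays bounded in one sufficiently high Sobolev norm, with a uniform chord-arc constant.

Near the rest state, much longer lifespans are known. Berti and Delort [BD] proved that, for almost all values of gravity and surface tension, even data of size $\epsilon$ live up to time $\epsilon^{-N}$ for any $N$. Berti, Maspero and Murgante [BMM] removed the parity assumption and allowed constant vorticity. Without surface tension one reaches $\epsilon^{-3}$ [BFP], and for three-dimensional capillarity-gravity waves $\epsilon^{-2}$ [FMM]. We refer to [Be] for a survey. In all these results the small parameter is the size of the whole solution.

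For periodic traveling waves the available information is mostly linear. The spectrum of small capillarity-gravity waves is analyzed in [HY, SW, HW], and that of large ones is computed numerically in [TC, SR]. On the nonlinear side, modulational instability of gravity waves is proved in [ChS]. The energy-momentum method [GSS], applied to water waves as in [Mi], gives stability only under the assumption that the solution exists and stays bounded in a stronger norm. It also requires a definite second variation. Long time results near traveling waves exist for other equations, namely Burgers–Hilbert [CCZ] and a forced $\beta$-plane model [FFM]. We know of no almost global existence result near a water wave of fixed nonzero amplitude.

Our aim is to prove such a result under the weakest possible assumption, the absence of growing modes.

A *Stokes wave* is an admissible solution $u(\alpha-ct)$ of (0.1) with $y$ smooth, even and $2\pi$-periodic. Equivalently,
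$$\psi=c\,\mathcal Hy,\qquad \frac{c^2}{2J^2}+gy-K=\text{const}.\tag{0.2}$$
For $g>-1$, $g\notin\{2,3,\dots\}$, an analytic *local sheet* of Stokes waves bifurcates from rest (see [OS]). It is parametrized by $g$ and by the small first Fourier coefficient $a$ of $y$:
$$y=a\cos\alpha+a^2y_2(g)\cos2\alpha+O(a^3),\qquad c=\sqrt{1+g}+a^2c_2(g)+O(a^3).\tag{0.3}$$

**Definition.** A *Stokes family* is a connected real analytic surface $\mathcal M$, together with a map $p\mapsto(g_p,c_p,u_p)$ into the set of Stokes waves, such that:

- the map is analytic with values in every Sobolev space;
- some open subset of $\mathcal M$ is a neighborhood, in the local sheet, of a point $(g_0,0)$ with $g_0>0$.

For instance, the local sheet extends to a family containing all the waves that can be joined to it through regular points of equation (0.2), with $g$ and $c$ counted among the unknowns.

We denote by $L_p$ the linearization of (0.1) at $u_p$ in the moving frame. We call $u_p$ *spectrally stable on $\mathbb T$* if $L_p$ has no eigenvalue with positive real part.

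**Theorem 0.1 (Almost global stability of Stokes waves).** *Let $\mathcal M$ be a Stokes family. There is a subset $\mathcal N\subset\mathcal M$ of zero measure such that, for any $p\in\mathcal M\setminus\mathcal N$ and any $q\geq1$, the following properties are equivalent.*

*(i) The wave $u_p$ is spectrally stable on $\mathbb T=\mathbb R/2\pi q\mathbb Z$.*

*(ii) For any $N\in\mathbb N^*$ there are integers $\rho,s_0$, and for any integer $s\ge s_0$ there are $\delta_0,C>0$, with the following property. If $0<\delta\le\delta_0$ and $u_0$ is smooth on $\mathbb T$ with $\|u_0-u_p\|_{s+\rho}\le\delta$, then the solution of (0.1) with datum $u_0$ exists and is smooth for $|t|\le\delta^{-N}$, and*
$$\sup_{|t|\le\delta^{-N}}\ \inf_{\theta\in\mathbb R}\ \|u(t)-u_p(\cdot-\theta)\|_s\le C\delta .$$

Property (i) holds for small waves, and also for some very large ones.

**Corollary 0.2.** *(a) Let $q\ge1$. For almost every $g>0$ there is $a_0>0$ such that (ii) holds for the wave (0.3), for almost every $a\in\,]-a_0,a_0[$.*

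*(b) Let $q=1$. Every admissible Crapper wave [Cr] has a neighborhood in the two-parameter family of its gravity perturbations [AAW] in which almost every wave satisfies (ii). In particular there are overhanging waves with $g>0$ that satisfy (ii).*

**Remarks.**

- The Hessian of the energy may have many negative directions on the level set of the momentum. This already happens for small waves when $q=1$ and $g>2$. The conserved quantities then give no control, even in the energy norm.
- Since $q$ is arbitrary, the theorem covers subharmonic perturbations. For almost every wave, linear instabilities such as that of Benjamin and Feir are the only obstruction to stability on all polynomial time scales.
- The conclusion loses $\rho$ derivatives, unlike [BD, BMM]. We prove nothing about infinite times. Crapper's waves themselves form a null set, so they may be exceptional.

## 0.2 Introduction to the proof

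In [BD] the paradifferential reductions and the normal form are carried out together, in classes of symbols expanded in powers of a small solution. We separate the two arguments and join them by interpolation.

*An energy inequality for large solutions.* For any $\rho$, and $s$ large enough, we show that a solution bounded in $X^s$ grows at most like $t^{1/2}$ in $X^{s+\rho}$. No smallness or non resonance is needed. The reduction to constant coefficients behind this estimate is that of [AB, BD], but we perform it on formal symbols only. It produces one symbol commuting with the flow, which we pair with the symplectic form.

*A formal normal form.* Near a wave with Diophantine frequencies, the Birkhoff normal form of order $r$ loses $\tau$ derivatives, where $\tau$ depends on $r$ but not on $s$. We make no attempt to remove this loss. If $\rho\gg N\tau$, interpolation with the energy inequality keeps the perturbation of size $\delta^{2/3}$ in $X^{s+\tau}$ up to time $\delta^{-N}$, and this suffices. Related uses of normal forms with losses appear in [Ba1, BFG].

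*Non resonance.* For small solutions one works with an explicit dispersion relation, as in [DS, BG]. Here no formula is available. Moreover, at zero amplitude some integer relations among the frequencies hold for every $g$. We show that a relation valid on a set of positive measure propagates through $\mathcal M$ to the rest state. There, the $a^2$ coefficient of the frequency of wave number $j$ has a pole at the value of $g$ for which the triad $(1,j,j+1)$ resonates. The pole of the largest wave number cannot be cancelled. Łojasiewicz's inequality makes this argument quantitative at high frequency.

From now on $q$ is fixed; the set $\mathcal N$ will be the union of the exceptional sets over all $q$. Wave numbers belong to $q^{-1}\mathbb Z$.

# 1. Hamiltonian formulation and good unknown

We call *expression* a function of $u$ built from $y,\psi$ by finitely many sums, products, multiplications by integer powers of $J$, and applications of $\partial_\alpha$, $\mathcal H$ and $\langle\cdot\rangle$. By (0.1), the time derivative of an expression along a solution is again an expression.

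We say that a map has *finite loss* if there is $m$ such that, for every large $s$, it is analytic from the Sobolev space of index $s+m$ to that of index $s$. The point is that $m$ does not depend on $s$. Expressions have finite loss.

To a variation $\delta y$ we associate
$$h=\Gamma_y\,\delta y=\operatorname{Im}(\bar Z_\alpha\,\delta Z),$$
which is $J$ times the normal displacement and has zero mean. The function $\delta Z/Z_\alpha$ is holomorphic in the lower half plane, with imaginary part $J^{-2}h$ on the boundary. Hence
$$\Gamma_y^{-1}h=\Pi\big(x_\alpha J^{-2}h+y_\alpha\mathcal H(J^{-2}h)\big).$$
Set $\varpi=\Gamma_y^*\psi$. The map $u\mapsto U=(y,\varpi)$ and its inverse are given by expressions.

The variables $U$ are canonical [Z, DLZ]. System (0.1) is $U_t=X_H(U)$, where $\Omega(X_H,\cdot)=dH$ and
$$\Omega(\delta U,\delta U')=\langle\delta y\,\delta\varpi'-\delta\varpi\,\delta y'\rangle,\qquad H=\tfrac12\langle\psi|D|\psi\rangle+\tfrac g2\langle(\operatorname{Im}Z)^2x_\alpha\rangle+\langle J\rangle .$$
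Because $\Gamma_yy_\alpha=y_\alpha$, the conserved momentum $\mathcal P=\langle y\psi_\alpha\rangle=\langle y\varpi_\alpha\rangle$ is quadratic in $U$, and $X_{\mathcal P}=-\partial_\alpha U$. Stokes waves are critical points of
$$H-c\mathcal P=\tfrac12\big\langle(\psi-c\mathcal Hy)|D|(\psi-c\mathcal Hy)\big\rangle+\mathcal V_c(y),\qquad d\mathcal V_c[\delta y]=\Big\langle\Big(\frac{c^2}{2J^2}+gy-K\Big)h\Big\rangle .\tag{1.1}$$

The *good unknown* is the Eulerian variation of the potential, evaluated on the surface:
$$w=\Pi\big(\delta\psi-\psi_\alpha\mathcal H(J^{-2}h)-bh\big).$$
The map $\mathcal G:(\delta y,\delta\psi)\mapsto z=(h,w)$ is an isomorphism of each $X^s$, and $\Omega(z,z')=\langle hw'-wh'\rangle$.

Along any smooth solution the linearized equations take the classical form [BHL, L]
$$z_t=Lz,\qquad L(h,w)=\big(|D|w-(vh)_\alpha,\ -\Pi(vw_\alpha+\mathcal Ah)\big),\tag{1.2}$$
where
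$$v=J^{-2}\psi_\alpha-\mathcal Hb,\qquad \mathcal Ah=-J^{-1}\partial_\alpha\big(J^{-1}\partial_\alpha(J^{-1}h)\big)+Vh,\qquad V=J^{-1}(\mathfrak a-K^2).$$
Here $v$ is the velocity of the particles in the variable $\alpha$, and $\mathfrak a$ is minus the normal derivative of the pressure. Both are expressions. The second equation is the variation of Bernoulli's law: a normal displacement $n=h/J$ changes the curvature by $n''+K^2n$, derivatives being taken in arclength.

For a Stokes wave in its moving frame, $L=L_p$ has coefficients
$$v=-cJ^{-2},\qquad V=J^{-1}\big(c^2J^{-2}K+gJ^{-1}x_\alpha-K^2\big).\tag{1.3}$$

In all cases the bilinear form
$$B(z,z')=\Omega(Lz,z')=\big\langle w|D|w'+v(hw'_\alpha+w_\alpha h')+h'\mathcal Ah\big\rangle$$
is symmetric. Consequently $B(Lz,z')=-B(z,Lz')$. We also have
$$B(z,\bar z)\ge C^{-1}\|z\|_0^2-C\|z\|_{-1}^2 .\tag{1.4}$$
For a Stokes wave, $B$ is the Hessian of $H-c\mathcal P$.

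# 2. Reduction to constant coefficients and energy inequality

A *formal symbol* is a series $\sum_{k\ge0}a_k(t,\alpha)\xi^{d-k/2}$ on $\xi>0$. It is extended to $\xi<0$ by complex conjugation. Symbols are composed by the rule $a\#a'=\sum_n\frac1{n!}\partial_\xi^na\,D^na'$. Orders of matrix symbols acting on $(h,w)$ are counted in the scale $X^s$, so that $L$ has order $3/2$.

**Lemma 2.1 (Formal reduction).** *The operator $\partial_t-L$ is formally conjugate to $\partial_t+i\operatorname{diag}(\mu^+,\mu^-)$, where, for $\sigma=\pm$,*
$$\mu^\sigma(t,\xi)=\sum_{k\ge0}m_k^\sigma(t)\,\xi^{(3-k)/2},\qquad m_0^\sigma=\sigma m_0,\quad m_0=\langle J\rangle^{-3/2},\quad m_1^+=m_1^-=m_1 .$$
*Every coefficient in the reduction, read in the variable $\alpha$, is obtained from $v$, $V$ and powers of $J$ and $\langle J\rangle$ by finitely many sums, products, derivatives, means and primitives.*

*Proof.* **Step 1: the principal part.** In the unknowns $J^{-3/2}D^{1/2}h\pm iw$, the symbol of $L$ becomes
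$$-i(\xi/J)^{3/2}\operatorname{diag}(1,-1)-iv\xi+(\text{order }1/2).$$

**Step 2: diagonalization.** An off-diagonal term of order $n\le1/2$ is removed by conjugating with $1+X$, where $X$ is off-diagonal of order $n-3/2$. The new terms have order at most $n-1/2$. Iterating, we obtain a diagonal symbol.

**Step 3: the highest order.** We use the variable $\beta$ given by $\beta_\alpha=J/\langle J\rangle$, $\beta(t,0)=0$. The entries become
$$-i\big(\sigma m_0\xi^{3/2}+(\beta_t+v\beta_\alpha)\xi\big)+(\text{order }1/2).$$

**Step 4: lower orders.** Let $-if(t,\beta)\xi^n$, $n\le1$, be the highest term of the entry $\sigma$ that still depends on $\beta$. We conjugate this entry by $e^F$, where
$$F=\phi(t,\beta)\xi^{n-1/2},\qquad \tfrac32\sigma m_0\,\phi_\beta=i\Big(f-\frac1{2\pi q}\int_{\mathbb T} f\,d\beta\Big).$$
The conjugation is a well defined formal series, since $\operatorname{ad}F$ lowers orders by at least $1/2$. It replaces $f$ by its mean. All other new terms, including those coming from $\partial_tF$, have order at most $n-1/2$. We iterate. Note that $\phi$ is purely imaginary when $n=1$. $\square$

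**Proposition 2.2 (Energy inequality).** *For any $\rho\in\mathbb N$ there is $s_0$ with the following property. For any integer $s\ge s_0$ and any $C_0$, there is $C$ such that every smooth solution of (0.1) with $\|u\|_s\le C_0$ and $J\ge C_0^{-1}$ on $[0,T]$ satisfies*
$$\|u(t)\|_{s+\rho}^2\le C\big(1+\|u(0)\|^2_{s+\rho}+t\big),\qquad0\le t\le T .$$

*Proof.* We denote by $T_a$ the paradifferential operator with symbol $a$, and use the standard calculus [Bo, Me]. Constants depend on $s,\rho,C_0$. The letter $m$ denotes integers independent of $s$ and $\rho$.

**Step 1: paralinearization.** Let $F$ be an expression. For smooth $u$, commutators of $\mathcal H$ with multiplications are smoothing. So $dF(u)$ is, modulo a smoothing operator, a finite sum $\sum(a_k+a_k'\mathcal H)\partial_\alpha^k$ whose coefficients are expressions. Call $F'$ its symbol. Then
$$\|F(u)-T_{F'}u\|_{H^{2s-m}}\le C.\tag{2.1}$$
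This follows by induction on the construction of $F$. For products and for powers of $J$ we use Bony's formulas, together with the fact that $T_aT_{a'}-T_{aa'}$ gains $s-m$ derivatives. For the other operations we use $\partial_\alpha T_a=T_a\partial_\alpha+T_{a_\alpha}$ and $\mathcal HT_a=T_a\mathcal H$, and note that means contribute only to the remainder.

Write (0.1) as $u_t=F(u)$. Equation (1.2) is the operator identity $\partial_t\mathcal G+\mathcal G\,dF(u)=L\mathcal G$. It therefore holds for the symbols, which are polynomial in $\xi$ on each half line. Following [AM], set $z=T_{\mathcal G}u$. By (2.1),
$$z_t=T_Lz+R,\qquad\|R\|_{2s-m}\le C .\tag{2.2}$$
On $\xi>0$ the symbol of $\mathcal G$ is triangular, with diagonal entries $Z_\alpha$ and $1$. So it is elliptic, and $1+\|z\|_{s+\rho}$ is comparable to $1+\|u\|_{s+\rho}$ when $s\ge\rho+m$. Also $\|z\|_s\le C$.

**Step 2: an invariant symbol.** Let $d=2(s+\rho)+3/2$. The symbol $\operatorname{diag}(-i,i)\xi^d$ commutes with the reduced operator of Lemma 2.1. Undoing the conjugations, we obtain a formal symbol $S$ of order $d$ such that
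$$\partial_tS=L\#S-S\#L.$$
We keep only its terms of order at least $d-2\rho-2$. The number of derivatives of $u$ entering their coefficients depends on $\rho$, but not on $d$. If $s\geq s_0(\rho)$, these coefficients and their time derivatives are therefore bounded in as many $C^k$ norms as the calculus requires. Hence $T_{\partial_tS}+[T_S,T_L]$ has order $d-2\rho$, with norm at most $C$.

**Step 3: the energy.** Set $E=\Omega(T_Sz,z)$. Steps 2 and 4 of Lemma 2.1 do not change the principal symbol of $S$. So $E$ has the positive principal symbol
$$\big(\langle J\rangle|\xi|/J\big)^d\big(J^{-3/2}|\xi|^{1/2}|h|^2+J^{3/2}|\xi|^{-1/2}|w|^2\big).$$
Gårding's inequality gives $C^{-1}\|z\|_{s+\rho}^2-C\le E\le C\|z\|_{s+\rho}^2$. By (2.2),
$$
\begin{aligned}
\frac{dE}{dt}={}&\Omega\big((T_{\partial_tS}+[T_S,T_L])z,z\big)+\big(\Omega(T_LT_Sz,z)+\Omega(T_Sz,T_Lz)\big)\\
&+\Omega(T_SR,z)+\Omega(T_Sz,R).
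\end{aligned}
$$
The first term is $O(\|z\|_s^2)$ by Step 2. So is the second one: $L$ is skew for $\Omega$, hence $T_L$ is skew up to an operator gaining $s-m$ derivatives. The last two terms are $O(\|R\|_{s+2\rho}\|z\|_s)$. Thus $|dE/dt|\le C$ if $s_0$ is large enough. $\square$

# 3. The spectrum of the linearized operator

For a Stokes wave, the numbers $m_k^\sigma$ do not depend on time. By the last assertion of Lemma 2.1, they are analytic functions on $\mathcal M$. By (1.3), $m_1=-c\langle J\rangle^{-2}$.

**Proposition 3.1 (Large eigenvalues).** *Let $\mathcal B$ be a closed coordinate ball in $\mathcal M$.*

*(i) For $p\in\mathcal B$, the operator $L_p$ has compact resolvent. Its spectrum is invariant, with multiplicities, under $\lambda\mapsto-\lambda$ and $\lambda\mapsto\bar\lambda$. There is $R_*$ such that the eigenvalues with $|\lambda|\ge R_*$ are imaginary and semisimple. Along an analytic path in $\mathcal B$, a branch of such eigenvalues of constant multiplicity satisfies $|\dot\lambda|\le C|\lambda||\dot p|$.*

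*(ii) There are real functions $\nu_n\in C^\infty(\mathcal B)$, defined for large $|n|$, $n\in q^{-1}\mathbb Z$, such that*
$$\sigma\,\nu_{\sigma j}\sim\sum_{k\geq0}m_k^\sigma\,j^{(3-k)/2}\quad\text{in }C^\infty(\mathcal B),\qquad j\to+\infty .\tag{3.1}$$
*There are also closed sets $E_d\subset\mathcal B$, increasing with $d$, whose union has full measure, with the following property. For $d$ large and $p\in E_d$, the numbers $\pm i\nu_n(p)$, $|n|\ge d$, are distinct simple eigenvalues. They include all the eigenvalues of modulus at least $R(d)$, where $R(d)$ does not depend on $p$.*

*(iii) If $\mathcal B$ lies in the local sheet, then for almost every $g>0$ with $(g,0)$ interior to $\mathcal B$, and every large $|n|$, the function $-i\nu_n$ is a simple eigenvalue on a neighborhood of $(g,0)$.*

*Proof.* We work on a slightly larger ball. By Borel's lemma, choose smooth functions $\tilde\nu_n$ having the expansion (3.1).

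**Step 1: quantization.** Given $P$, we stop the reduction of Lemma 2.1 after finitely many steps and quantize it. Its factors are elliptic pseudodifferential operators, a change of variable, and flows $\exp(\operatorname{Op}F)$. These flows are bounded on all Sobolev spaces, because $F$ has order at most $1/2$ and is imaginary at order $1/2$.

We obtain an operator $\mathcal U:X^s\to H^{s+1/2}(\mathbb T;\mathbb C^2)$ and an operator $\mathcal U'$ in the opposite direction, such that
$$\mathcal U\mathcal U'-1,\qquad\mathcal U'\mathcal U-1,\qquad\mathcal UL+i\mathcal D\,\mathcal U$$
have order $-P$, uniformly in $p$. The operator $\mathcal D$ is diagonal in the Fourier basis. Apart from finitely many, its eigenvalues are $\tilde\nu_n$ and $-\overline{\tilde\nu_n}$.

Let $\mathbf e_n$ be the basis vector with eigenvalue $\tilde\nu_n$, and $z_n=\mathcal U'\mathbf e_n$. For any $k$, if $P$ is large enough,
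$$\|(L+i\tilde\nu_n)z_n\|_0\le C|n|^{-k}\|z_n\|_0 .\tag{3.2}$$
By (1.4), $B(z_n,\bar z_n)\gtrsim\|z_n\|_0^2$ for large $|n|$. Since $B(Lz_n,\bar z_n)$ is imaginary, $\operatorname{Im}\tilde\nu_n=O(|n|^{-\infty})$. So the $m_k^\sigma$ are real, and we take $\tilde\nu_n$ real.

**Step 2: a resolvent estimate.** Let $f=(L-\lambda)z$ with $|\lambda|$ large. Iterating $z=\lambda^{-1}(Lz-f)$ gives
$$\|z\|_{-3k/2}\le C_k\big(|\lambda|^{-k}\|z\|_0+\|f\|_0\big).\tag{3.3}$$
Combined with Step 1, this yields for every $k$
$$\min\big(1,\operatorname{dist}(\lambda,\{\pm i\tilde\nu_n\})\big)\,\|z\|_0\le C_k\big(\|f\|_0+|\lambda|^{-k}\|z\|_0\big).\tag{3.4}$$
The operator $L-\lambda:X^{3/2}\to X^0$ is a compact perturbation of an invertible one, so it has index zero. Hence $L$ has compact resolvent, and each large eigenvalue $\lambda$ is within $O(|\lambda|^{-\infty})$ of some $\pm i\tilde\nu_n$. The symmetries of the spectrum hold because $L$ is real and Hamiltonian.

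**Step 3: end of the proof of (i).** By (1.4) and (3.3), an eigenvector with a large eigenvalue satisfies $B(z,\bar z)\simeq\|z\|_0^2$. As $L$ is skew for $B$, the eigenvalue is imaginary and semisimple. Differentiating $B_p(z,\cdot)=\lambda\Omega(z,\cdot)$ along a branch gives $\dot\lambda/\lambda=\dot B(z,\bar z)/B(z,\bar z)$, which is $O(|\dot p|)$.

**Step 4: isolated eigenvalues.** Suppose that $|n|$ is large and that, at the point $p$,
$$|\tilde\nu_n-\tilde\nu_{n'}|\ge\tfrac12|n|^{-3}\quad\text{for all }n'\ne n .\tag{3.5}$$
By (3.4), the resolvent is $O(|n|^3)$ on the circle of radius $|n|^{-3}/8$ centered at $-i\tilde\nu_n$. By (3.2) and the maximum principle, this circle encloses an eigenvalue.

Suppose it enclosed two, counted with multiplicity. We could then combine two $B$-orthogonal eigenvectors into a vector $z\neq0$ with $\mathcal Uz\perp\mathbf e_n$ and $\|(L+i\tilde\nu_n)z\|_0=O(|n|^{-k})\|z\|_0$. By (3.5) and (3.3) this is impossible for large $k$. So the circle encloses exactly one eigenvalue $-i\hat\nu_n$, and $\hat\nu_n-\tilde\nu_n=O(|n|^{-\infty})$.

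The resolvent bound shows that $\hat\nu_n$ extends holomorphically in $p$ to a complex ball of radius $|n|^{-5}$, where it is $O(|n|^{3/2})$. So its derivatives of each order are bounded by powers of $|n|$. On the real part of this ball, (3.5) persists up to a constant factor, so $\hat\nu_n-\tilde\nu_n=O(|n|^{-\infty})$ there. By interpolation, all derivatives of $\hat\nu_n-\tilde\nu_n$ at $p$ are $O(|n|^{-\infty})$.

Let $\chi$ be smooth, with $\chi(t)=0$ for $|t|\le1/2$ and $\chi(t)=1$ for $|t|\ge3/4$. Set
$$\nu_n=\tilde\nu_n+(\hat\nu_n-\tilde\nu_n)\prod_{n'\ne n}\chi\big(|n|^3(\tilde\nu_n-\tilde\nu_{n'})\big).$$
Locally, at most one factor of the product differs from $1$. Hence $\nu_n$ satisfies (3.1). Let $E_d$ be the set where $|\tilde\nu_n-\tilde\nu_{n'}|\ge|n|^{-3}$ for all $|n|\ge d$ and all $n'\ne n$. It has the property stated in (ii).

**Step 5: the measure of $\bigcup E_d$.** For large indices of the same sign, the gaps $|\tilde\nu_n-\tilde\nu_{n'}|$ are at least $C^{-1}|n|^{1/2}$. For indices of opposite signs we have, in $C^1(\mathcal B)$,
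$$m_0^{-1}(\tilde\nu_j-\tilde\nu_{-j'})=j^{3/2}-j'^{3/2}+(j+j')\,\frac{m_1}{m_0}+O\big((j+j')^{1/2}\big).$$
This can be small only if $j\simeq j'$. The analytic function $m_1/m_0$ equals $-\sqrt{1+g}$ on $\{a=0\}$, so its gradient vanishes only on a null set. Near any other point, the set where the above quantity is $O((j+j')^{-3})$ has measure $O((j+j')^{-4})$. The Borel–Cantelli lemma gives (ii). The same argument on the line $\{a=0\}$ gives (iii). $\square$

# 4. Normal forms and proof of the main theorem

The next statement is proved in Section 5.

**Proposition 4.1 (Non resonance condition).** *For almost every $p\in\mathcal M$ the following holds. The wave is not flat, and zero is an eigenvalue of $L_p$ of algebraic multiplicity two. The other eigenvalues $\pm\lambda_1,\pm\lambda_2,\dots$, ordered by modulus, are simple, and $|\lambda_k|\simeq k^{3/2}$. For any $r$ there are $\tau_0$ and $C$ such that*
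$$\Big|\sum_k\ell_k\lambda_k\Big|\ge C^{-1}\big(\max\{k:\ell_k\ne0\}\big)^{-\tau_0}\tag{4.1}$$
*for all integers $\ell_k$ with $0<\sum|\ell_k|\le r$.*

In this section $p$ is such a point. We write $u_*$ and $U_*$ for the wave.

## 4.1 Elimination of the translations

We identify $U-U_*$ with the pair $(h,w)$ that it defines as a variation at $U_*$. This linear identification is symplectic, and has finite loss in both directions. So there is a fixed $m$ such that, near the wave and for all large $s$,
$$\|u-u_*\|_s\le C\|U-U_*\|_{s+m},\qquad\|U-U_*\|_s\le C\|u-u_*\|_{s+m}.\tag{4.2}$$

The generalized kernel of $L_p$ is a symplectic plane. It is spanned by $e_0=\partial_\alpha U_*$ and a smooth real vector $e_1$ with $\Omega(e_0,e_1)=1$. Let $Y^s\subset X^s$ be its symplectic orthogonal. It is invariant under $L_p$, and it is $B$-orthogonal to $e_0$ and $e_1$.

We use a standard symplectic slice (compare [Ba2]). Let $U(t)$ be a solution close to the translates of $U_*$. The implicit function theorem gives $\theta(t)$ such that $\tilde U=U(t,\cdot+\theta(t))$ satisfies $\Omega(\tilde U-U_*,e_1)=0$. This means that
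$$\tilde U=U_*+\kappa e_1+z,\qquad z\in Y .$$
The conserved quantity $I=\mathcal P(U)-\mathcal P(U_*)$ equals $-\kappa+\mathcal P(\kappa e_1+z)$. So $\kappa=\kappa(I,z)$ is analytic, with linear part $-I$. Set
$$H_{\rm red}(I,z)=(H-c\mathcal P)\big(U_*+\kappa(I,z)e_1+z\big).$$

For $\zeta\in Y$, the vector $\tilde\zeta=\zeta+d_z\kappa[\zeta]e_1$ is tangent to the level set of $\mathcal P$. Since $\tilde U_t=X_H(\tilde U)-\dot\theta X_{\mathcal P}(\tilde U)$, we get
$$\Omega(z_t,\zeta)=\Omega(\tilde U_t,\tilde\zeta)=dH[\tilde\zeta]=d_zH_{\rm red}[\zeta].$$
Thus $z$ solves the Hamiltonian system
$$z_t=X_{\rm red}(I,z)=L_pz+(\text{terms of degree at least two in }(I,z)).\tag{4.3}$$
The field $X_{\rm red}$ has finite loss. Indeed, it is the projection on $Y$ of $X_H(\tilde U)+\dot\theta\,\partial_\alpha\tilde U$, where $\dot\theta=-\Omega(X_H(\tilde U),e_1)/\Omega(\partial_\alpha\tilde U,e_1)$.

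## 4.2 Formal normal form

Assume now that the wave is spectrally stable. Then we may write $\lambda_k=-i\Lambda_k$ with $\Lambda_k>0$.

**Lemma 4.2 (Normal modes).** *There are eigenvectors $\varphi_k$ and signs $\epsilon_k$ such that every real $z\in Y^s$, $s\ge0$, has an expansion $z=\sum(z_k\varphi_k+\bar z_k\bar\varphi_k)$ with*
$$\|z\|_s^2\simeq\sum_kk^{2s+3/2}|z_k|^2 .$$
*In these coordinates Hamilton's equations read $\dot z_k=-i\epsilon_k\partial_{\bar z_k}H$, and $\frac12B(z,z)=\sum\epsilon_k\Lambda_k|z_k|^2$.*

*Proof.* On the complexification of $Y^0$, the Hermitian form $B(z,\bar z')$ is non degenerate. By (1.4) it has finitely many negative squares. The compact operator $iL_p^{-1}$ is self-adjoint for this form. By Pontryagin's theorem [Bog, Ch. IX], it has an invariant non positive subspace whose dimension is the number of negative squares.

The eigenvalues are simple and imaginary. So this subspace is spanned by eigenvectors, which are mutually orthogonal and not isotropic. Its orthogonal complement is therefore a Hilbert space for $B$, with an equivalent norm, and the spectral theorem applies there. We normalize the eigenvectors by $B(\varphi_k,\bar\varphi_k)=\epsilon_k\Lambda_k$. This proves the lemma for $s=0$.

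By ellipticity, $\|z\|_{3n/2}\simeq\|L_p^nz\|_0$ on $Y$ for $n\in\mathbb N$. The general case follows by interpolation. $\square$

**Proposition 4.3 (Approximate invariants).** *For any $r$ there are $\tau$ and a polynomial map $\Psi(I,z)$ with the following property. Let $s$ be large. As long as $\varepsilon=|I|+\|z\|_{s+\tau}$ is small, smooth solutions of (4.3) satisfy*
$$\|\Psi(I,z)-z\|_s\le C\varepsilon^2,\qquad\Big|\frac d{dt}\sum_kk^{2s+3/2}|\Psi_k(I,z)|^2\Big|\le C\varepsilon^{r+1}\|\Psi(I,z)\|_s .$$

*Proof.* Consider a homogeneous polynomial vector field of degree $d$ in $(z,\bar z)$, possibly multiplied by a power of $I$. By Lemma 4.2, it has finite loss if and only if there is $m$ such that, for all large $s$, its coefficients satisfy
$$|X_{k_0;k_1,\dots,k_d}|\le C_s\,k_0^{-s}(k_1\cdots k_d)^{s+m}.\tag{4.4}$$
Necessity follows by testing on basis vectors. Sufficiency follows by summation, after increasing $m$ by a fixed amount.

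Fields of finite loss are stable under Lie brackets. By (4.4), they are also stable under deletion of monomials, and under multiplication of the coefficients by numbers of size $O((k_0\cdots k_d)^{\tau_0})$. For the last property, apply (4.4) with $s+\tau_0$ in place of $s$.

We now apply the usual Birkhoff algorithm to $H_{\rm red}$, giving degree one to the parameter $I$. The monomial $I^n\prod z_k^{a_k}\bar z_k^{a'_k}$ has divisor $\sum(a_k-a'_k)\Lambda_k$. By (4.1), this divisor has a polynomially bounded inverse unless $a=a'$. So every generating function has a vector field of finite loss.

Truncating the Lie series, we obtain a map $\Psi=z+(\text{terms of degrees }2,\dots,r)$ and a real polynomial Hamiltonian $\mathcal Z$, depending only on $I$ and on the $|z_k|^2$. Both $\Psi$ and $X_{\mathcal Z}$ have finite loss, and
$$d_z\Psi\,[X_{\rm red}]-X_{\mathcal Z}(I,\Psi)$$
vanishes to order $r+1$ at the origin. This map has finite loss, so its $Y^s$ norm is $O(\varepsilon^{r+1})$, with $\tau$ independent of $s$. Finally, $X_{\mathcal Z}$ preserves the modulus of each coordinate. $\square$

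## 4.3 Proof of Theorem 0.1

**(i) implies (ii).** By time reversal, combined with the reflection $\alpha\to-\alpha$, it suffices to consider $t\geq0$. Take $r=2N+1$, let $\tau$ be given by Proposition 4.3, and set
$$\tau'=\tau+2m,\qquad\rho=(6N+9)\tau' .$$
Let $s$ be large enough for Proposition 2.2 to apply with this $\rho$.

Denote by $\tilde u(t)=u(t,\cdot+\theta(t))$ the recentered solution. Initially $|\theta|+|I|+\|\tilde u-u_*\|_{s+\rho}\le C\delta$. Assume that
$$\|\tilde u(t)-u_*\|_s\le\delta^{3/4}\quad\text{on }[0,T],\qquad T\le\delta^{-N}.\tag{4.5}$$
Proposition 2.2 gives $\|\tilde u-u_*\|_{s+\rho}\le C\delta^{-N/2}$. By interpolation,
$$\|\tilde u-u_*\|_{s+\tau'}\le C\,\delta^{\frac34-(\frac34+\frac N2)\frac{\tau'}\rho}=C\delta^{2/3}.$$
By (4.2), we get $|I|+\|z\|_{s+m+\tau}\le C\delta^{2/3}$. Proposition 4.3, applied at level $s+m$, gives
$$\|z(t)\|_{s+m}\le C\big(\delta+\delta^{4/3}+T\delta^{2(r+1)/3}\big)\le C\delta .$$
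Using (4.2) again, $\|\tilde u(t)-u_*\|_s\le C\delta$. For small $\delta$ this improves (4.5) strictly.

Under (4.5) the surface is uniformly chord-arc. The local theory and a continuity argument therefore extend the solution, with this bound, up to time $\delta^{-N}$.

**(ii) implies (i).** Suppose that $\lambda$ is an eigenvalue with $\operatorname{Re}\lambda>0$, and let $L_p\varphi=-\lambda\varphi$, $\varphi\ne0$. Choose a smooth real variation $f$ with $\Omega(f,\varphi)\ne0$. Take data whose first order variation is $\delta f$.

If (ii) holds, then $|I|+\|z(t)\|_{s-m}=O(\delta)$ for $t\le C^{-1}\delta^{-1}$. By (4.3), the function $\zeta=\Omega(z,\varphi)$ satisfies
$$\dot\zeta=\lambda\zeta+O(\delta^2),\qquad\zeta(0)=\delta\,\Omega(f,\varphi)+O(\delta^2).$$
So $|\zeta(t)|\ge C^{-1}\delta e^{t\operatorname{Re}\lambda}$. For a large fixed $t$ and small $\delta$, this contradicts $\zeta=O(\delta)$. $\square$

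# 5. Proof of some auxiliary results

## 5.1 Frequencies of small waves

In this subsection $g>0$, $\omega(j)=(|j|^3+g|j|)^{1/2}$, and $c=\omega(1)$ denotes the speed at $a=0$. At $a=0$ the eigenvalues of $L$ are $-i\omega_j^\sigma$, $j\neq0$, with
$$\omega_j^\sigma=\sigma\omega(j)-cj,\qquad e_j^\sigma=\Big(1,-\frac{i\sigma\omega(j)}{|j|}\Big)e^{ij\alpha},\qquad G_j^\sigma=-i\Omega(e_j^\sigma,\bar e_j^\sigma)=\frac{2\sigma\omega(j)}{|j|}.$$
Each pair of opposite eigenvalues is represented by some $(j,\sigma)$ with $j>0$. The double zero corresponds to $(1,+)$.

For $j>0$, $j\ne1$, the function $\omega(j)=\sqrt{j(c^2+j^2-1)}$ of $c$ has its own branch points $c^2=1-j^2$. So these functions are linearly independent modulo rational functions of $c$. In particular, outside a discrete set of values of $g$, zero has multiplicity two and the other eigenvalues in a given disc are simple.

Expand $B=B_0+aB_1+a^2B_2+\cdots$ along (0.3). The coefficients of $B_1$ contain only the harmonics $e^{\pm i\alpha}$. By second order perturbation theory, a simple frequency $\omega_j^\sigma$ continues as $\omega_j^\sigma+a^2T_j^\sigma+O(a^3)$, where
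$$G_j^\sigma T_j^\sigma=B_2(e_j^\sigma,\bar e_j^\sigma)+\sum_{\substack{j'=j\pm1\ne0\\ \sigma'=\pm}}\frac{|B_1(e_j^\sigma,\bar e_{j'}^{\sigma'})|^2}{G_{j'}^{\sigma'}\,(\omega_j^\sigma-\omega_{j'}^{\sigma'})}.\tag{5.1}$$
The right hand side is an explicit algebraic function of $j$, and defines $T_j^\sigma$ for all real $j>0$ with $(j,\sigma)\ne(1,+)$.

The linearization of (0.2) at rest is the multiplier $(k-1)(k-g)$ on $\cos k\alpha$. Hence $y_2$ and $c_2$ are rational functions of $c$, whose only pole in $\{g>0\}$ is at $g=2$. It follows that $T_j^\sigma$ is meromorphic in $g>0$.

Set $F_j^\sigma=(\omega_j^\sigma,T_j^\sigma)$. Let $\mathcal R$ be the space of pairs $(f_0,f_2)$ of functions of $g>0$ such that $f_0$ is rational in $c$, and $f_2$ is meromorphic with no pole except possibly at $g=2$.

**Lemma 5.1 (Independence).** *The pairs $F_j^\sigma$, for real $j>0$, $j\ne1$, and $\sigma=\pm$, are linearly independent modulo $\mathcal R$. Moreover $F_1^-\in\mathcal R\setminus\{0\}$.*

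*Proof.* **Resonant triads.** For $k_1,k_2>0$, the equation $\omega(k_1+k_2)=\omega(k_1)+\omega(k_2)$ is equivalent to $2\omega(k_1)\omega(k_2)=3k_1k_2(k_1+k_2)$. This in turn is equivalent to
$$\frac{9k_1k_2(k_1+k_2)^2}{4(k_1^2+g)(k_2^2+g)}=1 .$$
The left hand side decreases in $g$ and equals $9/4$ at $g=k_1k_2$. So there is a unique root $g=\gamma(k_1,k_2)>k_1k_2$. At this root, the logarithmic derivative of the left hand side in $k_1$ is
$$\frac1{k_1}+\frac2{k_1+k_2}-\frac{2k_1}{k_1^2+g}>0 .$$
Therefore $\gamma$ is strictly increasing in each variable. Also $\gamma(1,1)=2$.

A denominator in (5.1) vanishes only if the triad formed by $1$, $j$ and $|j'|$ is resonant.

- For $j'=j+1$, this requires $\sigma=\sigma'=+$ and $g=\gamma(j,1)$.
- For $j'=j-1$, it requires $g=\gamma(j-1,1)$ if $j>1$, and $g=\gamma(j,1-j)$ if $j<1$. Both values are smaller than $\gamma(j,1)$.

In particular $F_1^-\in\mathcal R$. It is nonzero since $\omega_1^-=-2c$.

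**The pole is present.** To first order in $a$, (1.3) gives
$$J=1+a\cos\alpha,\qquad v=-c+2ac\cos\alpha,\qquad V=g-a(c^2+g)\cos\alpha .$$
Hence
$$B_1(e_j^+,\bar e_{j+1}^+)=c\big(\omega(j)+\omega(j+1)\big)-\tfrac12\big(3j^2+3j+1+c^2+g\big).$$
At $g=\gamma(j,1)$ we have $\omega(j+1)=\omega(j)+c$ and $2c\,\omega(j)=3j(j+1)$. Since $c^2=1+g$, the coupling equals $\frac32j(j+1)\ne0$. So $T_j^+$ has a pole at $\gamma(j,1)$ when $j\neq1$.

**Conclusion.** Suppose that a finite sum $\sum_{j\ne1}\ell_j^\sigma F_j^\sigma$ lies in $\mathcal R$. The first components give $\ell_j^+=\ell_j^-$ for all $j$. If these coefficients are not all zero, let $j$ be the largest index with $\ell_j^+\ne0$. Among all the terms of the sum, only $T_j^+$ has a pole at $\gamma(j,1)$. Since $\gamma(j,1)\ne2$, this is a contradiction. $\square$

We now relate $F_j^\sigma$ to the functions $m_k^\sigma$. Fix a compact interval $\mathcal I\subset\,]0,\infty[\,\setminus\{2\}$ such that $\mathcal I\times\{0\}$ lies in the piece of local sheet contained in $\mathcal M$. For $f$ analytic on $\mathcal M$, set
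$$\Theta f=\big(f,\tfrac12\partial_a^2f\big)\big|_{a=0},$$
viewed as a pair of functions on $\mathcal I$.

**Lemma 5.2 (Expansion at infinity).** *We have $\Theta m_k^\sigma\in\mathcal R$. For large real $j$, and uniformly on $\mathcal I$, there is a convergent expansion*
$$F_j^\sigma=\sum_{k\ge0}(\Theta m_k^\sigma)\,j^{(3-k)/2}.\tag{5.2}$$

*Proof.* As $j\to\infty$, the denominators $\omega_j^\sigma-\omega_{j'}^{\sigma'}$ in (5.1) are equivalent to $\pm\frac32j^{1/2}$ or to $\pm2j^{3/2}$. So $F_j^\sigma$ has a convergent Laurent expansion in $j^{-1/2}$. Its coefficients are polynomials in $g,c,y_2,c_2$, with $y_2,c_2$ occurring only in the second component. They therefore belong to $\mathcal R$.

At $a=0$ the operator $L$ has constant coefficients, so $\mu^\sigma(\xi)$ is the expansion of $\sigma\omega(\xi)-c\xi$. By Proposition 3.1 (iii), for almost every $g$ and all large $j\in q^{-1}\mathbb N$, the function $\sigma\nu_{\sigma j}$ is the branch issued from $\omega_j^\sigma$. Its Taylor coefficients of orders $0$ and $2$ in $a$ thus form $F_j^\sigma$. Comparing with (3.1) identifies the Laurent coefficients for almost every $g$, hence for all $g\in\mathcal I$. $\square$

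## 5.2 Absence of exact resonances

Let the circle $|\lambda|=R$ avoid the spectrum at some point of $\mathcal M$. For $p$ near this point, the characteristic polynomial of $L_p$ on the enclosed spectral subspace is even and depends analytically on $p$. It vanishes at zero when the wave is not flat, hence everywhere by continuity. So it has the form $\lambda^2Q_p(\lambda^2)$.

We may therefore list the spectrum, with multiplicities, as $0,0,\pm\lambda_1,\pm\lambda_2,\dots$. At this stage the $\lambda_k$ may vanish or coincide.

**Proposition 5.3.** *For almost every $p$, the numbers $\lambda_k(p)$ are linearly independent over $\mathbb Q$.*

*Proof.* Fix nonzero integers $\ell_1,\dots,\ell_n$. Let $\Sigma(R)$ be the set of those $p$ such that
$$\sum_{i=1}^n\pm\ell_i\lambda_{k_i}(p)=0$$
for some signs and some distinct labels $k_i$ with $|\lambda_{k_i}|\le R$. It suffices to show that every $\Sigma(R)$ is a null set.

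Locally, the product of these sums over all signs and all labels inside a larger circle is a symmetric polynomial in the roots of $Q_p$. It is therefore analytic in $p$. So if $\Sigma(R)$ has positive measure, then some $\Sigma(R')$ has an interior point. We assume this and seek a contradiction.

**Propagation.** Let $\mathcal B$ be a closed coordinate ball whose interior contains an interior point $p_0$ of $\Sigma(R')$. We claim that $\mathcal B\subset\Sigma(R'')$ for some $R''$.

Join $p_0$ to any point of $\mathcal B$ by a segment $p(t)$. Near each $t_0$, the eigenvalues in a given disc are convergent Puiseux series in $t-t_0$. Fixing a determination of the fractional power on each side of $t_0$ labels them continuously across $t_0$.

Near the origin of the segment there are finitely many choices of branches and signs. One of them must satisfy the relation on an uncountable set, hence identically on an interval. An identity between Puiseux series that holds on one side of $t_0$ holds on the other side too. So the relation continues along the segment, with distinct labels, as long as the branches involved stay bounded.

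By Proposition 3.1 (i) and Gronwall's lemma, these branches stay bounded by $C(R'+R_*)$. This proves the claim.

**Contradiction at the rest state.** Since $\mathcal M$ is connected, a finite chain of balls shows that some $\Sigma(R'')$ contains a neighborhood of a point $(g_0,0)$ of the local sheet, with $g_0>0$. Choose $g_1$ close to $g_0$ such that, at $(g_1,0)$, zero has multiplicity two and the other eigenvalues of modulus at most $R''+1$ are simple.

Near $(g_1,0)$ these eigenvalues are analytic, and finitely many analytic relations cover a neighborhood. So one relation holds identically. Its Taylor coefficients of orders $0$ and $2$ in $a$ give a nontrivial linear relation among the $F_j^\sigma$, $(j,\sigma)\neq(1,+)$. This relation holds on an interval, and by analytic continuation for all $g>0$. This contradicts Lemma 5.1. $\square$

In particular, for almost every $p$ the $\lambda_k$ are nonzero and distinct up to sign.

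## 5.3 Non resonance condition

Let $\mathcal B$ and $\nu_n$ be as in Proposition 3.1, and let $p_0$ be an interior point of $\mathcal B$.

**Lemma 5.4 (Transversality).** *Let $W$ be a finite dimensional space of complex analytic germs at $p_0$, and let $r\geq1$. There are $n_*,M,C_0,C$ and a neighborhood of $p_0$ on which*
$$\max_{|\beta|\le M}\Big|\partial_p^\beta\Big(f+\sum_n\ell_n\nu_n\Big)\Big|\ge C^{-1}\big(\max\{|n|:\ell_n\ne0\}\big)^{-C_0}.$$
*This holds for every $f\in W$ and all integers $\ell_n$ supported in $|n|\ge n_*$ with $0<\sum|\ell_n|\le r$.*

*Proof.* We enlarge $W$ so that it contains the $m_k^\sigma$ with $k\le3$. Let $\mathbf M$ be the linear span of all the $m_k^\sigma$. Its elements are analytic on $\mathcal M$, so they are determined by their germs at $p_0$. By Lemma 5.2, $\mathcal R_0=\Theta(W\cap\mathbf M)$ is a finite dimensional subspace of $\mathcal R$. The map
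$$\bar\Theta:W+\mathbf M\to L^2(\mathcal I)^2/\mathcal R_0,\qquad f+\mu\mapsto\Theta\mu\pmod{\mathcal R_0},$$
is well defined and linear. Denote by $\|\cdot\|_*$ the Hilbert norm of the quotient.

**Step 1: a lower bound at the rest state.** Fix $d\le r$ and signs $\sigma_1,\dots,\sigma_d$, and set $x_i=j_i^{-1/2}$. By (5.2), the Gram determinant of the vectors $x_i^3F_{j_i}^{\sigma_i}$ in the quotient is analytic on a small closed cube $[0,x_*]^d$. By Lemma 5.1, it can vanish there only at the zeros of
$$\Delta=\prod_ix_i\prod_{i<i',\ \sigma_i=\sigma_{i'}}(x_i-x_{i'}).$$
Łojasiewicz's inequality [BiM, Theorem 6.4] bounds it below by a constant times a power of $|\Delta|$.

Suppose that the pairs $(j_i,\sigma_i)$ are distinct, with $j_i\in q^{-1}\mathbb N$ large and $j_i\le j$. Then $|\Delta|$ is bounded below by a constant times a negative power of $j$. Hence there is $C_0$, depending only on $W$ and $r$, such that for nonzero integers $\ell_i$
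$$\Big\|\sum_{i\le d}\ell_iF_{j_i}^{\sigma_i}\Big\|_*\ge C^{-1}j^{-C_0}.\tag{5.3}$$

**Step 2: the lowest cluster.** Write the support of $\ell$ as $n_i=\sigma_ij_i$ with $j_1\le j_2\le\cdots$, and set $A=2C_0+2$. Let $d$ be the first index such that $j_{d+1}>j_d^A$, or the last index if there is none. Then $j_d\le j_1^{A^r}$.

Fix an integer $P\ge2+2(C_0+1)A^r$, and let $\mathbf E$ be the span of $W$ and of the $m_k^\sigma$ with $k\le P$. This is a finite dimensional space of analytic germs. So there is $M$ such that the jet of order $M$ at $p_0$ is injective on $\mathbf E$. By continuity, for $p$ near $p_0$,
$$\|\bar\Theta e\|_*\le C\max_{|\beta|\le M}|\partial^\beta e(p)|,\qquad e\in\mathbf E .\tag{5.4}$$

We use (3.1) up to $k=3$ for the indices $i>d$, and up to $k=P$ for the indices $i\le d$. This gives, in the $C^M$ norm,
$$f+\sum_n\ell_n\nu_n=e+O\big(j_d^{-C_0-1}\big),\qquad e\in\mathbf E .$$
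The function $f$ and the terms with $i>d$ contribute to $e$ only elements of $W$. So, by (5.2),
$$\bar\Theta e=\sum_{i\le d}\sigma_i\ell_{n_i}F_{j_i}^{\sigma_i}+O\big(j_d^{-C_0-1}\big).$$
By (5.3) and (5.4), the jet of order $M$ of $f+\sum\ell_n\nu_n$ has size at least $C^{-1}j_d^{-C_0}-Cj_d^{-C_0-1}$. We conclude by taking $n_*$ large. $\square$

**Proof of Proposition 4.1.** The assertions on multiplicities follow from Proposition 5.3. The estimate $|\lambda_k|\simeq k^{3/2}$ follows from Proposition 3.1 (ii).

It remains to prove (4.1). Fix $r$, a ball $\mathcal B$ and a large $d$. Let $p_0\in E_d$ be an interior point of $\mathcal B$ at which Proposition 5.3 holds. By a countable covering, it suffices to prove (4.1) for almost every $p\in E_d$ near $p_0$.

We choose inductively radii $R(d)<R_0<\dots<R_{r+1}$, none of which is the modulus of an eigenvalue at $p_0$. The nonzero eigenvalues of modulus less than $R_i$ are simple at $p_0$, so they define analytic germs. Let $W_i$ be their span. We take $R_{i+1}$ so large that $|\nu_n(p)|>R_{i+1}$, for some $p\in\mathcal B$, forces $|n|\ge n_*(W_i,r)$.

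Let $p\in E_d$ be close to $p_0$. A combination of order at most $r$ of the $\lambda_k(p)$ involves no eigenvalue from at least one of the $r+1$ annuli $R_i\le|\lambda|\le R_{i+1}$. Up to a factor $\sqrt{-1}$, it is therefore the value at $p$ of a function
$$\Phi=f+\sum_{|n|\ge n_*(W_i,r)}\ell_n\nu_n,$$
where $f$ belongs to a fixed finite subset of $W_i$.

Only finitely many such functions have $\ell=0$. For the others, let $j$ be the largest $|n|$ in the support of $\ell$. There are $O(j^r)$ functions with a given $j$. Their derivatives up to order $M+1$ are $O(j^{3/2})$, and Lemma 5.4 applies to them.

Cover a neighborhood of $p_0$ by balls of radius $C^{-1}j^{-C_0-3/2}$. On each ball, some directional derivative of order at most $M$ of $\operatorname{Re}\Phi$ or $\operatorname{Im}\Phi$ stays larger than $C^{-1}j^{-C_0}$ in absolute value. Recall the elementary estimate: $|\phi^{(k)}|\ge\eta$ on an interval, with $k\geq1$, implies $\operatorname{meas}\{|\phi|\le\epsilon\}\le C_k(\epsilon/\eta)^{1/k}$. It follows that, for $\tau_0$ large,
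$$\operatorname{meas}\{|\Phi|\le j^{-\tau_0}\}\le Cj^{C_1-\tau_0/M},$$
where $C_1$ does not depend on $\tau_0$.

For large $\tau_0$ these measures have a finite sum. By the Borel–Cantelli lemma, for almost every $p$ all but finitely many combinations satisfy $|\Phi(p)|>j^{-\tau_0}$. By Proposition 5.3 the remaining ones are nonzero for almost every $p$. Since $j$ is comparable to the largest label $k$ involved, (4.1) follows. $\square$

This completes the proof of Theorem 0.1.

## 5.4 Proof of Corollary 0.2

It suffices to check spectral stability. The arguments are of a classical kind, and we include them for completeness. The non degeneracy of Crapper's waves is due to Okamoto and Shōji [OS], and the criterion used below is that of [Sa, GSS].

**Small waves.** Outside a discrete set of values of $g>0$, at $a=0$ zero has multiplicity two and the other eigenvalues of modulus at most $R_*+1$ are simple. For small $a$ they stay imaginary, by the symmetry $\lambda\mapsto-\bar\lambda$, and zero remains double. The larger eigenvalues are imaginary by Proposition 3.1 (i). Part (a) follows from Theorem 0.1 and Fubini's theorem.

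**Crapper's waves.** Let $q=1$ and $g=0$. These waves are given by
$$Z_\alpha=\Big(\frac{1+Ae^{-i\alpha}}{1-Ae^{-i\alpha}}\Big)^2,\qquad y=4\sum_{n\ge1}A^n\cos n\alpha,\qquad c^2=\frac{1-A^2}{1+A^2}.$$
They are admissible for $0<A<A_*\approx0.4547$ and overhang for $A>\sqrt2-1$. The momentum
$$\mathcal P=8A^2(1-A^2)^{-3/2}(1+A^2)^{-1/2}$$
increases with $A$, while $c$ decreases. So $d\mathcal P/dc<0$.

We first compute the kernel of $B$. For any admissible surface, with $f=\log J$,
$$\frac{c^2}{2J^2}-K-\frac{c^2}2=e^{-f}\big(|D|f-c^2\sinh f\big),$$
and this function is orthogonal to $x_\alpha$. If its variation at a Crapper wave is constant, that constant is therefore zero. By (1.1), the kernel of $B$ corresponds to real functions $\phi=\delta f$ of zero mean such that $|D|\phi=c^2\cosh(f)\,\phi$. Here
$$c^2\cosh f=\frac{2(1-A^4)}{1+A^4-2A^2\cos2\alpha}-c^2 .$$
In terms of the Fourier coefficients $\phi_n$ and of $b_n=(|n|+c^2)\phi_n$, the equation reads
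$$(1+A^4)b_n-A^2(b_{n+2}+b_{n-2})=2(1-A^4)\phi_n .$$
The sequence $\phi_n=A^n$ solves these equations for $n\ge2$. The Wronskian of two solutions is constant, so in each parity class it is the only decaying solution up to a factor. For even $n$ the factor is zero, since $\phi_0=0$. For odd $n$, the equation with $n=1$ and the relation $\phi_{-1}=\bar\phi_1$ force the factor to be imaginary. So the kernel of $B$ is spanned by the translation $e_0$.

The Morse index of $B$ is therefore independent of $A\in\,]0,A_*[$. At $A=0$ the form is nonnegative with a two dimensional kernel, so the index is at most one. Differentiating the equation of the wave in $c$ gives $B(\partial_cU,\cdot)=d\mathcal P$. Hence $B(\partial_cU,\partial_cU)=d\mathcal P/dc<0$, and the index is exactly one.

The kernel is odd, so the implicit function theorem continues each Crapper wave to small $g$, as in [AAW]. Together with the local sheet near $(0,0)$, these waves form a Stokes family parametrized by $(g,a)$, with $a=4A$ when $g=0$. Near each Crapper wave the kernel remains one dimensional, the index remains one, and $d\mathcal P/dc<0$.

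At such a wave, $B$ is nonnegative on $\ker d\mathcal P$, which is the $B$-orthogonal of $\partial_cU$. It vanishes there only on multiples of $e_0$. An eigenvector $z$ with $\operatorname{Re}\lambda\ne0$ would satisfy $B(z,\bar z)=0$ and $d\mathcal P[z]=-\Omega(e_0,z)=0$. It would then be a multiple of $e_0$, which is impossible. So these waves are spectrally stable, and Theorem 0.1 gives (b). $\square$

# Bibliography

[AAW] B. Akers, D. Ambrose, J. D. Wright, Gravity perturbed Crapper waves, Proc. R. Soc. A 470 (2014).

[AB] T. Alazard, P. Baldi, Gravity capillary standing water waves, Arch. Ration. Mech. Anal. 217 (2015).

[AM] T. Alazard, G. Métivier, Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves, Comm. PDE 34 (2009).

[AmM] D. Ambrose, N. Masmoudi, The zero surface tension limit of two-dimensional water waves, Comm. Pure Appl. Math. 58 (2005).

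[Ba1] D. Bambusi, Galerkin averaging method and Poincaré normal form for some quasilinear PDEs, Ann. Sc. Norm. Super. Pisa 4 (2005).

[Ba2] D. Bambusi, Asymptotic stability of ground states in some Hamiltonian PDEs with symmetry, Comm. Math. Phys. 320 (2013).

[BD] M. Berti, J.-M. Delort, *Almost Global Solutions of Capillary-Gravity Water Waves Equations on the Circle*, Springer, 2018; arXiv:1702.04674.

[Be] M. Berti, Long time dynamics of space periodic water waves, arXiv:2512.22115.

[BFG] J. Bernier, E. Faou, B. Grébert, Long time behavior of the solutions of NLW on the $d$-dimensional torus, Forum Math. Sigma 8 (2020).

[BFP] M. Berti, R. Feola, F. Pusateri, Birkhoff normal form and long time existence for periodic gravity water waves, Comm. Pure Appl. Math. 76 (2023).

[BG] D. Bambusi, B. Grébert, Birkhoff normal form for partial differential equations with tame modulus, Duke Math. J. 135 (2006).

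[BHL] J. T. Beale, T. Hou, J. Lowengrub, Growth rates for the linearized motion of fluid interfaces away from equilibrium, Comm. Pure Appl. Math. 46 (1993).

[BiM] E. Bierstone, P. Milman, Semianalytic and subanalytic sets, Publ. Math. IHÉS 67 (1988).

[BMM] M. Berti, A. Maspero, F. Murgante, Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence, Ann. PDE 10 (2024).

[Bo] J.-M. Bony, Calcul symbolique et propagation des singularités pour les équations aux dérivées partielles non linéaires, Ann. Sci. ENS 14 (1981).

[Bog] J. Bognár, *Indefinite Inner Product Spaces*, Springer, 1974.

[CCZ] Á. Castro, D. Córdoba, F. Zheng, Stability of traveling waves for the Burgers–Hilbert equation, Anal. PDE 16 (2023).

[ChS] G. Chen, Q. Su, Nonlinear modulational instability of the Stokes waves in 2D full water waves, Comm. Math. Phys. 402 (2023).

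[CoS] D. Coutand, S. Shkoller, Well-posedness of the free-surface incompressible Euler equations with or without surface tension, J. Amer. Math. Soc. 20 (2007).

[Cr] G. Crapper, An exact solution for progressive capillary waves of arbitrary amplitude, J. Fluid Mech. 2 (1957).

[DKSZ] A. Dyachenko, E. Kuznetsov, M. Spector, V. Zakharov, Analytical description of the free surface dynamics of an ideal fluid, Phys. Lett. A 221 (1996).

[DLZ] A. Dyachenko, Y. Lvov, V. Zakharov, Five-wave interaction on the surface of deep fluid, Physica D 87 (1995).

[DS] J.-M. Delort, J. Szeftel, Long-time existence for small data nonlinear Klein–Gordon equations on tori and spheres, Int. Math. Res. Not. (2004).

[FFM] R. Feola, L. Franzoi, R. Montalto, Long time dynamics close to large amplitude quasi-periodic traveling waves in two dimensional forced rotating fluids, arXiv:2604.09302.

[FMM] R. Feola, R. Montalto, F. Murgante, Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves, arXiv:2604.20968.

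[GSS] M. Grillakis, J. Shatah, W. Strauss, Stability theory of solitary waves in the presence of symmetry I, J. Funct. Anal. 74 (1987).

[HW] T.-Y. Hsiao, X. Wang, Spectral structure of the Benjamin–Feir instability in deep-water gravity-capillary Stokes waves, arXiv:2604.16724.

[HY] V. M. Hur, Z. Yang, Stable and unstable capillary-gravity waves, arXiv:2311.01368.

[L] D. Lannes, Well-posedness of the water-waves equations, J. Amer. Math. Soc. 18 (2005).

[Me] G. Métivier, *Para-differential Calculus and Applications to the Cauchy Problem for Nonlinear Systems*, Edizioni della Normale, 2008.

[Mi] A. Mielke, On the energetic stability of solitary water waves, Phil. Trans. R. Soc. A 360 (2002).

[OS] H. Okamoto, M. Shōji, *The Mathematical Theory of Permanent Progressive Water-Waves*, World Scientific, 2001.

[Sa] P. Saffman, The superharmonic instability of finite-amplitude water waves, J. Fluid Mech. 159 (1985).

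[SR] J. Shelton, A. Rook, On the stability of large-amplitude gravity-capillary surface waves, arXiv:2604.23762.

[SW] C. Sun, E. Wahlén, On the spectral stability of periodic capillary-gravity waves, arXiv:2509.17534.

[TC] R. Tiron, W. Choi, Linear stability of finite-amplitude capillary waves on water of infinite depth, J. Fluid Mech. 696 (2012).

[Z] V. Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, J. Appl. Mech. Tech. Phys. 9 (1968).
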